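\documentclass[oneside]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\hb}{\mathbf{h}}
\newcommand{\mb}{\mathbf{m}}
\newcommand{\sbf}{\mathbf{s}}
\newcommand{\vb}{\mathbf{v}}
\newcommand{\xb}{\mathbf{x}}
\newcommand{\yb}{\mathbf{y}}
\numberwithin{equation}{section}

\begin{document}

\title{Burgess bounds for Gowers norms and for products of linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a non-principal character to a prime modulus $q$ is Gowers
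uniform of every order, with a power saving, on every interval of length
$q^{1/4+\ep}$. The method extends Burgess's exponent $1/4$ to short mixed
character sums evaluated at any fixed system of linear forms, however far
the number of forms exceeds the number of variables.
\end{abstract}

\section{Introduction}
Throughout, $q$ is a prime and $\chi$ is a non-principal character modulo
$q$. Completing the sum
\[ S(N,H)=\sum_{N<x\le N+H}\chi(x) \]
reveals cancellation when $H>q^{1/2+\ep}$. Burgess \cite{Bur62},
\cite{Bur63} reached shorter intervals with the estimate
\begin{equation}\label{Burgess}
S(N,H)\ll_r H^{1-\frac1r}q^{\frac{r+1}{4r^2}}\log q\qquad (r\ge1).
\end{equation}
For $H=q^{1/4+\kappa}$ this saves a factor $q^{\delta}$, with
$\delta\sim\kappa^2$ as $\kappa\to0$. The zero-free half-plane announced
in \cite{OAI} gives much more when $N=0$, but for general $N$ the exponent
$1/4$ has not been lowered.

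The same exponent is known when the summand carries a factor
$e(f(x))=e^{2\pi i f(x)}$, with $f$ a real polynomial. Linear $f$ were
treated by Burgess \cite{Bur88} and by Friedlander and Iwaniec
\cite{FI93}, and general $f$ by Enflo \cite{Enf95} and Chang \cite{Cha10}.
Heath-Brown and Pierce \cite{HBP15} then obtained $\delta\sim\kappa^2$ for
every degree. They drew attention to a harder problem, which is to
evaluate $\chi$ itself at a polynomial of degree greater than one.

We shall study this problem for the sums
\begin{equation}\label{Sdef}
S=\sum_{\xb\in\Bcal}e(f(\xb))\prod_{i=1}^t\chi_i(L_i(\xb)+c_i).
\end{equation}
Here $\Bcal$ is a cube of side $H$ anywhere in $\Z^n$, the $\chi_i$ are
non-principal characters modulo $q$, the $c_i$ lie in $\Fq$, and the $L_i$
are non-zero, pairwise non-proportional linear forms over $\Fq$.

For $n$ linearly independent forms the exponent $1/4$ was reached by
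Bourgain and Chang \cite{BC10}. See Pierce \cite{Pie16} and Kerr
\cite{Ker14} for mixed sums, and Chu \cite{Chu25} for forms over extension
fields. Some dependent systems, such as $x,y,x+y$, reduce by Fourier
analysis to sums with a linear phase. In general, the best range available
for $t>n$ comes from the work of Pierce and Xu \cite{PX20} and Pierce
\cite{Pie20} on homogeneous polynomials. It requires
\begin{equation}\label{PX}
H>q^{\frac12-\frac1{2(n+1)}+\ep},
\end{equation}
an exponent which is $1/3$ for $n=2$ and tends to $1/2$ as $n$ grows.
Chu \cite{Chu26} has recently treated inhomogeneous polynomials in many
variables, under a condition on the singular locus which excludes products
of linear forms.

The basic dependent system is the one defining the Gowers norms. Write
$\Ccal$ for complex conjugation and $|\om|=\om_1+\dots+\om_k$. For a
finitely supported function $g:\Z\to\C$ put
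\[ U_k(g)=\sum_{x\in\Z}\sum_{\hb\in\Z^k}\prod_{\om\in\{0,1\}^k}
\Ccal^{|\om|}g(x+\om\cdot\hb), \]
and let $U_k(N,H)=U_k(\chi\mathbf 1_{(N,N+H]})$. Trivially
$U_k(N,H)\ll H^{k+1}$. The corresponding complete sums were studied by
Fouvry, Kowalski and Michel \cite{FKM13}. Our first result is a Burgess
bound of every order.

\begin{thm}\label{thm_Gowers}
Let $k\ge2$ and $r\ge1$. For $H\le q$ put
$H_0=\min(H,q^{\frac14+\frac1{2(k+1)}})$. Then
\[ U_k(N,H)\ll_{k,r,\ep}H^{k+1}H_0^{-\frac1r}\,
q^{\frac{(k+1)r+1}{4(k+1)r^2}+\ep}, \]
uniformly in $N$.
\end{thm}

Since $U_1(N,H)=|S(N,H)|^2$, the case $k=1$ of this formula is
(\ref{Burgess}) with $2r$ in place of $r$. For $H=q^{1/4+\kappa}$ the
theorem saves $q^\delta$, with $\delta\sim(k+1)\kappa^2$ (see Section
\ref{sec_r}).

To describe the result for (\ref{Sdef}) we need two pieces of notation.
Given positive integers $k$ and $d$, not both equal to $1$, set
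\[ (D,r_0)=\begin{cases}(0,1)&\text{if }d<k,\\[1mm]
\left(\frac{2kd}{2k+1}\binom{2k+d}{d},\ (d+1)\binom{2k+d}{d}\right)
&\text{if }d\ge k.\end{cases} \]
For an integer $r\ge r_0$ let $R=(k+1)r-D$, so that $R\ge r$, and put
\begin{equation}\label{Edef}
E(V)=\min\big(V,q^{\frac12+\frac1{k+1}}\big)^{-\frac1{2r}}\,
q^{\frac{R+1}{4rR}}.
\end{equation}
Next, the \emph{height} $\hh$ of $L_1,\dots,L_t$ is the least positive
integer with the following property. For every ordered pair $i\ne j$ there
is a vector $\vb\in\Z^n$, with entries of size at most $\hh$, such that
$L_i(\vb)=0$ and $L_j(\vb)\ne0$ in $\Fq$.

\begin{thm}\label{thm_forms}
Let $t\ge2$, $k=t-1$ and $r\ge r_0$, and let $f$ be a real polynomial of
degree at most $d$. If $\hh q^{1/(2R)}\le H\le q$, then the sum
(\ref{Sdef}) satisfies
\[ S\ll_{n,t,d,r,\ep}H^nE(H^2)^{1/2^k}q^\ep. \]
In particular, for each $\kappa>0$ there is a $\delta=\delta(t,d,\kappa)>0$
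such that $S\ll H^nq^{-\delta}$ whenever
\begin{equation}\label{range}
\max(\hh,q^{1/4})\,q^{\kappa}\le H\le q.
\end{equation}
\end{thm}

The implied constants do not depend on the forms, the shifts $c_i$, the
position of the cube, or the orders of the characters. As $\kappa\to0$ one
may take $\delta\sim t2^{1-t}\kappa^2$, whatever the degree of $f$.

If the forms have integer coefficients of size at most $C$, then
$\hh\le C$, as one sees from a non-zero $2\times2$ minor of $L_i$ and
$L_j$. Thus (\ref{PX}) is replaced by Burgess's range for every fixed
system, and indeed for all coefficients up to $q^{1/4}$. Moreover, by the
pigeonhole principle each form vanishes at some non-zero vector with
entries at most $q^{1/n}$, and a second, random form vanishes there with
probability $1/q$. Hence for $n\ge4$ all but a proportion $t^2/q$ of the
systems over $\Fq$ have $\hh\le q^{1/4}$. The theorem does not contain
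\cite{BC10}, where the height is unrestricted.

Theorem \ref{thm_forms} comes from a more general estimate, in which only
one factor of the summand has any arithmetic structure.

\begin{thm}\label{thm_general}
Let $\Bcal\subset\Z^n$ be a box with sides $H_1,\dots,H_n\le q$. Let $L$
be a linear form over $\Fq$ taking at least $Y$ values on $\Bcal$. For
$1\le j\le k$ let $\vb_j\in\Z^n$ satisfy $L(\vb_j)\ne0$, and let
$g_j:\Z^n\to\C$ satisfy $|g_j|\le1$ and $g_j(\xb+\vb_j)=g_j(\xb)$. Suppose
that $r\ge r_0$, that $K\ge q^{1/(2R)}$, and that
$K\max(1,|v_{j,i}|)\le H_i$ for all $i,j$. Then for every $c\in\Fq$ and
every real polynomial $f$ of degree at most $d$,
\[ \sum_{\xb\in\Bcal}e(f(\xb))\chi(L(\xb)+c)\prod_{j=1}^kg_j(\xb)
\ll_{n,k,d,r,\ep}|\Bcal|\,E(KY)^{1/2^k}q^\ep. \]
\end{thm}

The case $n=k=1$ recovers the saving $\delta\sim\kappa^2$ of \cite{HBP15}.

We record three consequences. The first counts linear patterns, for
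instance arithmetic progressions of any fixed length.

\begin{thm}\label{thm_roots}
Under the condition (\ref{range}), the number of $\xb$ in a cube of side
$H$ for which all of $L_1(\xb)+c_1,\dots,L_t(\xb)+c_t$ are primitive roots
modulo $q$ is
\[ \Big(\frac{\varphi(q-1)}{q-1}\Big)^tH^n+O_{n,t,\kappa}(H^nq^{-\delta}),
\qquad \delta=\delta(t,\kappa)>0. \]
The same holds, with main term $2^{-t}H^n$, if each $L_i(\xb)+c_i$ is
required instead to have a prescribed Legendre symbol $\pm1$.
\end{thm}

The second concerns sums in one variable, for almost all members of a
family of polynomial arguments.

\begin{thm}\label{thm_onevar}
Let $t\ge1$, $d\ge0$ and $\kappa>0$. Suppose that
$q^\kappa\le K\le H\le q/2$ and $HK\ge q^{1/2+\kappa}$. Then for any
weights $|w(x)|\le1$,
\[ \sum_{0<h\le K}\ \sup_{\deg f\le d}\Big|\sum_{N<x\le N+H}
w(x)e(f(x))\chi\big((x+h)(x+2h)\cdots(x+th)\big)\Big|\ll HKq^{-\delta}, \]
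where $\delta>0$ and the implied constant depend only on $t,d,\kappa$.
\end{thm}

The third allows irreducible non-linear factors, as in
$\chi(x(x+y^2)(x+2y^2))$. It combines Theorem \ref{thm_Gowers} with a
theorem of Kravitz, Kuca and Leng \cite{KKL}, which is used nowhere else.

\begin{thm}\label{thm_poly}
Let $P_1,\dots,P_t\in\Z[y]$ have the same degree $\ell\ge1$ and distinct
leading coefficients. If $H=M^\ell$ and $q^{1/4+\kappa}\le H\le q$, then
\[ \sum_{N<x\le N+H}\ \sum_{0<y\le M}
\chi\big(x(x+P_1(y))\cdots(x+P_t(y))\big)\ll HMq^{-\delta}, \]
where $\delta>0$ and the implied constant depend only on $\kappa$ and the
$P_i$.
\end{thm}

These results fall short of the original problem in one variable. We
obtain nothing new for an individual sum such as $\sum\chi(x(x+1))$, and
we do not lower the exponent $1/4$ in (\ref{Burgess}).

The loss in (\ref{PX}) arises because the Burgess shift leads to a
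complete sum in $n$ variables. We shift instead by
$a(b_1\vb_1+\dots+b_k\vb_k)$, with one long variable $a$ shared among all
the directions and with the $b_j$ very short. Cauchy's inequality then
removes the $g_j$, and what remains depends only on the single residue
$(L(\xb)+c)/a$.

Several ingredients have earlier sources. Shifts by a product go back to
Vinogradov and Karatsuba, and we use them as in \cite{FI93}. Enflo
\cite{Enf95} combined differencing with the Burgess method in order to
remove a polynomial phase. Babai, Nisan and Szegedy \cite{BNS92} combined
the same use of Cauchy's inequality with the Weil bound, for complete
sums. Finally, it was Chang \cite{Cha10} who summed over all possible
phases, and Heath-Brown and Pierce \cite{HBP15} who evaluated that sum by
Vinogradov's mean value theorem. Pierce \cite{Pie16} did so in several
variables.

In the proofs we may assume that $q$ is large in terms of the fixed
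parameters. The endpoints of intervals and boxes are integers.

\section{The Burgess method with box norms}\label{sec_method}
Let $B<q$ be a positive integer and write $[B]=\{1,\dots,B\}$. For
$\bb=(b_{j,0},b_{j,1})_{j\le k}\in[B]^{2k}$ and $\om\in\{0,1\}^k$ let
$\bb_\om=(b_{1,\om_1},\dots,b_{k,\om_k})$. The box norm of a function
$\Phi:[B]^k\to\C$ is defined by
\[ \|\Phi\|^{2^k}=B^{-2k}\sum_{\bb\in[B]^{2k}}\prod_{\om\in\{0,1\}^k}
\Ccal^{|\om|}\Phi(\bb_\om). \]
We need the following standard consequences of Cauchy's inequality
\cite[Appendix B]{GT10}.

\begin{lemma}\label{lem_box}
The sum above is non-negative, and $\|\cdot\|$ is a seminorm. If
$G_1,\dots,G_k$ are bounded by $1$ on $[B]^k$, and $G_j$ does not depend
on the $j$-th variable, then
\[ \Big|B^{-k}\sum_{b\in[B]^k}\Phi(b)G_1(b)\cdots G_k(b)\Big|\le\|\Phi\|.\]
\end{lemma}

Fix non-zero $w_1,\dots,w_k\in\Fq$. All our estimates will be uniform in
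these. For $z\in\Fq$ define
\[ T(z)=\sup_{\phi}\big\|\chi(z+w_1b_1+\dots+w_kb_k)\,
e(\phi(b_1,\dots,b_k))\big\|^{2^k}, \]
where $\phi$ runs over real polynomials of degree at most $d$. Our aim in
this section is to bound $T$ on average over the residues produced by the
Burgess shift.

Put $\sigma_\om(\bb)=\sum_jw_jb_{j,\om_j}\in\Fq$ and
\[ X(z,\bb)=\prod_{\om}\Ccal^{|\om|}\chi(z+\sigma_\om(\bb)). \]
Let $\Ncal$ be the set of $\bb\in[B]^{2k}$ for which the $2^k$ residues
$\sigma_\om(\bb)$ are distinct. If $\om_j\ne\om_j'$, the equation
$\sigma_\om=\sigma_{\om'}$ determines $b_{j,0}$ from the other variables.
Hence $\Ncal$ omits only $O_k(B^{2k-1})$ vectors.

When the box norm is expanded, the phase becomes
$\sum_\om(-1)^{|\om|}\phi(\bb_\om)$, a polynomial in $\bb$ of degree at
most $d$. It vanishes identically if $d<k$, since each monomial of $\phi$
then omits a variable. It follows that
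\begin{equation}\label{TW}
T(z)\le W(z)+O_k(B^{-1}),\qquad
W(z)=B^{-2k}\sup_\Theta\Big|\sum_{\bb\in\Ncal}X(z,\bb)e(\Theta(\bb))\Big|.
\end{equation}
Here $\Theta=0$ if $d<k$, while for $d\ge k$ it runs over all real
polynomials of degree at most $d$ in $2k$ variables.

The moments of $W$ are bounded in the next two propositions, which we
prove in Sections \ref{sec_complete} and \ref{sec_phase}.

\begin{prop}\label{prop_nophase}
If $d<k$, then for every $r\ge1$,
\[ \sum_{z\in\Fq}W(z)^{2r}\ll_{k,r}qB^{-(k+1)r}+q^{1/2}. \]
\end{prop}

\begin{prop}\label{prop_phase}
If $d\ge\max(k,2)$, then for every $r\ge r_0$,
\[ \sum_{z\in\Fq}W(z)^{2r}\ll_{k,d,r,\ep}qB^{D-(k+1)r}+q^{1/2}B^\ep. \]
\end{prop}

We must also know that the residues $(L(\xb)+c)/a$ seldom coincide. The
following lemma is proved in Section \ref{sec_lemma}. For $n=1$ it is
essentially \cite[Lemma 12.7]{IK04}.

\begin{lemma}\label{lem_A}
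Let $1\le A<q$ be an integer, and let $\Bcal\subset\Z^n$ be a box whose
sides are all at least $A$. Let $L$ be a non-zero linear form over $\Fq$
taking at least $Y$ values on $\Bcal$. For $c,z\in\Fq$ put
\[ \Acal(z)=\#\{(\xb,a)\in\Bcal\times[A]:\ L(\xb)+c=az\}. \]
Then
\[ \sum_z\Acal(z)^2\ll_n(A|\Bcal|)^2\Big(\frac1q+\frac{\log q}{AY}\Big). \]
\end{lemma}

Together these give the estimate on which all our theorems rest.

\begin{lemma}\label{lem_key}
Let $r\ge r_0$, $B=\lfloor q^{1/(2R)}\rfloor$, $B\le K\le q$ and
$A=\lfloor K/B\rfloor$. Let $\Bcal$ be a box whose sides are all at least
$K$, on which the non-zero form $L$ takes at least $Y$ values. Then
\[ \frac1{A|\Bcal|}\sum_{a\le A}\sum_{\xb\in\Bcal}
T\Big(\frac{L(\xb)+c}{a}\Big)\ll_{n,k,d,r,\ep}E(KY)q^\ep. \]
\end{lemma}

\begin{proof}
As $q$ is large we have $B\ge2$, and so $A<q$. Write
$V=\min(KY,q^{1/2+1/(k+1)})$. Then $V\le q$ and $AY\ge V/(2B)$. Since
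$B^R\gg q^{1/2}$, the two propositions give
$\sum_zW(z)^{2r}\ll q^{1/2+\ep}$. H\"older's inequality shows that
\[ \sum_z\Acal(z)W(z)\le\Big(\sum_z\Acal(z)\Big)^{1-\frac1r}
\Big(\sum_z\Acal(z)^2\Big)^{\frac1{2r}}
\Big(\sum_zW(z)^{2r}\Big)^{\frac1{2r}}. \]
Now $\sum_z\Acal(z)=A|\Bcal|$, so by Lemma \ref{lem_A} the average of $W$
is
\[ \ll\Big(\frac{B\log q}{V}\,q^{\frac12+\ep}\Big)^{\frac1{2r}}
\ll E(KY)q^\ep. \]
The error term in (\ref{TW}) is also acceptable, because
\[ B^{-1}\ll q^{-\frac1{2R}}\le q^{-\frac1{2(k+1)r}}\le E(KY).\qedhere \]
\end{proof}

\section{The complete character sums}\label{sec_complete}
For $\underline{\bb}=(\bb^{(1)},\dots,\bb^{(2r)})\in\Ncal^{2r}$ let
\[ \Sigma(\underline{\bb})=\sum_{z\in\Fq}\prod_{i=1}^r
X(z,\bb^{(i)})\overline{X(z,\bb^{(r+i)})}. \]
Call $\underline{\bb}$ \emph{good} if some residue occurs exactly once
among the $2^{k+1}r$ numbers $\sigma_\om(\bb^{(i)})$, and \emph{bad}
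otherwise.

\begin{lemma}\label{lem_Weil}
If $\underline{\bb}$ is good then
$|\Sigma(\underline{\bb})|\le2^{k+1}rq^{1/2}$.
\end{lemma}

\begin{proof}
Since $\overline\chi(u)=\chi(u^{q-2})$, the summand is $\chi(F(z))$ for a
monic polynomial $F$ with at most $2^{k+1}r$ distinct roots. One root has
multiplicity $1$ or $q-2$, and neither number is divisible by the order of
$\chi$. Weil's bound \cite[Theorem 11.23]{IK04} now gives the result.
\end{proof}

A bad tuple is a family of cubes in which every vertex is shared. The
cubes need not be equal in pairs, so the count usual in the Burgess method
does not apply. We use Shearer's inequality \cite{CGFS86} instead. It
states that if $\Omega\subseteq\Fq^{\Pi}$, and if $\Pi_1,\dots,\Pi_s$ are
subsets of the finite set $\Pi$ covering each element at least twice, then
\begin{equation}\label{Shearer}
|\Omega|^2\le\prod_{i=1}^s|\Omega_i|,
\end{equation}
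where $\Omega_i$ is the projection of $\Omega$ to $\Fq^{\Pi_i}$.

\begin{lemma}\label{lem_bad}
There are $O_{k,r}(B^{(3k-1)r})$ bad tuples.
\end{lemma}

\begin{proof}
Fix $b^{(i)}_{j,0}$ for all $i\le2r$ and $2\le j\le k$. This can be done
in $B^{2r(k-1)}$ ways. It leaves at most $B^{k+1}$ choices for each
$\bb^{(i)}$, and $\bb^{(i)}$ is then determined by the residues
$\sigma_\om(\bb^{(i)})$.

Fix also the partition $\Pi$ of the pairs $(i,\om)$ into classes on which
$\sigma_\om(\bb^{(i)})$ takes the same value. There are $O_{k,r}(1)$
possibilities. The bad tuples with these data correspond injectively to a
set $\Omega\subseteq\Fq^\Pi$. Let $\Pi_i$ consist of the classes
containing a pair $(i,\om)$. Each class has at least two members, because
the tuple is bad. These have different first entries, because each
$\bb^{(i)}$ lies in $\Ncal$. So (\ref{Shearer}) applies with
$|\Omega_i|\le B^{k+1}$, and gives $|\Omega|\le B^{(k+1)r}$. Finally
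$2r(k-1)+(k+1)r=(3k-1)r$.
\end{proof}

When $d<k$ we have
$\sum_zW(z)^{2r}=B^{-4kr}\sum_{\underline{\bb}}\Sigma(\underline{\bb})$.
Proposition \ref{prop_nophase} follows on applying Lemma \ref{lem_Weil} to
the good tuples, and Lemma \ref{lem_bad} with $|\Sigma|\le q$ to the rest.

\subsection{Proof of Theorem \ref{thm_Gowers}}
We first show that the Gowers sum is dominated by box norms taken along
short progressions, with any common difference we please.

\begin{lemma}\label{lem_vdC}
Suppose that $g$ is supported on $H$ consecutive integers, and that $a$ is
a positive integer with $aB\le H$. Then for every $k\ge1$,
\[ U_k(g)\le(2H)^k\sum_{x\in\Z}\big\|g(x+ab_1+\dots+ab_k)\big\|^{2^k}. \]
\end{lemma}

\begin{proof}
We have $\sum_xg(x)=\sum_xB^{-1}\sum_{b\le B}g(x+ab)$, and at most $2H$
values of $x$ contribute on the right. Cauchy's inequality gives the case
$k=1$.

For $k\ge2$ and $\hb\in\Z^{k-1}$ put
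$g_\hb(x)=\prod_{\om\in\{0,1\}^{k-1}}\Ccal^{|\om|}g(x+\om\cdot\hb)$. Then
$U_k(g)=\sum_\hb U_1(g_\hb)$. We apply the case $k=1$ to each $g_\hb$,
expand the square, and sum over $\hb$. This gives
\[ U_k(g)\le2HB^{-2}\sum_{b,b'\le B}U_{k-1}(g_{b,b'}),\qquad
g_{b,b'}(x)=g(x+ab)\overline{g(x+ab')}. \]
Each $g_{b,b'}$ is supported on $H$ consecutive integers, so the lemma
follows by induction.
\end{proof}

Now take $d=1$ and $w_1=\dots=w_k=1$, so that $D=0$ and $R=(k+1)r$. The
assertion of Theorem \ref{thm_Gowers} is that
$U_k(N,H)\ll H^{k+1}E(H^2)q^\ep$. Let $B=\lfloor q^{1/(2R)}\rfloor$. If
$H<B$ then $E(H^2)\ge1$ and there is nothing to prove. Otherwise let
$A=\lfloor H/B\rfloor$.

For any box $\Bcal\subset\Z^n$ with sides at most $q$, Fourier inversion
gives
\begin{equation}\label{Fourier}
\mathbf 1_\Bcal(\yb)=\int_{[0,1]^n}\psi(\xi)e(\xi\cdot\yb)\,d\xi,\qquad
\int_{[0,1]^n}|\psi(\xi)|\,d\xi\ll_n(\log q)^n,
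\end{equation}
with $\psi(\xi)=\sum_{\xb\in\Bcal}e(-\xi\cdot\xb)$. We use this for the
interval $(N,N+H]$. If $g=\chi\mathbf 1_{(N,N+H]}$ and $a\le A$, then the
triangle inequality and the multiplicativity of $\chi$ show that
\[ \big\|g(x+ab_1+\dots+ab_k)\big\|^{2^k}\ll_k(\log q)^{2^k}T(x/a). \]
The left side vanishes unless $N-kH<x\le N+H$. Averaging Lemma
\ref{lem_vdC} over $a$, we find that
\[ U_k(N,H)\ll_kH^k(\log q)^{2^k}\,\frac1A\sum_{a\le A}\
\sum_{N-kH<x\le N+H}T(x/a). \]
Lemma \ref{lem_key}, with $n=1$ and $K=Y=H$, completes the proof.

\subsection{Choosing $r$}\label{sec_r}
Let $H=q^{1/4+\kappa}$ with $0<\kappa\le1/(2k+2)$, and allow any $d$. Then
$E(H^2)=q^{-\delta_0}$, where
\[ \delta_0=\frac1r\Big(\kappa-\frac1{4R}\Big). \]
We take the least $r\ge r_0$ for which $R\ge1/(2\kappa)$. This ensures
that $\delta_0\ge\kappa/(2r)>0$ and that $q^{1/(2R)}\le q^\kappa$. As
$\kappa\to0$ we have $R=1/(2\kappa)+O_{k,d}(1)$, whence
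\[ \delta_0=(k+1)\kappa^2+O_{k,d}(\kappa^3). \]
The degree $d$ affects only the error term. Since $E$ is non-increasing,
there is also a power saving for all larger $H$.

\section{Inclusion of the polynomial phase}\label{sec_phase}
We turn to Proposition \ref{prop_phase}. Let $\beta$ run over the
multi-indices in $2k$ variables with $1\le|\beta|\le d$, and let
$\bb^\beta$ denote the corresponding monomial. Then $\sum_\beta|\beta|=D$.
Write $J(B)$ for the number of solutions of
\begin{equation}\label{system}
\sum_{i=1}^r(\bb^{(i)})^\beta=\sum_{i=1}^r(\bb^{(r+i)})^\beta
\qquad(1\le|\beta|\le d)
\end{equation}
with $\bb^{(i)}\in[B]^{2k}$. Parsell, Prendiville and Wooley
\cite[Theorem 1.1]{PPW13} proved that
\begin{equation}\label{PPW}
J(B)\ll_{k,d,r,\ep}B^{4kr-D+\ep}
\end{equation}
when $d\ge2$ and $r\ge(d+1)\big(\binom{2k+d}{d}-1\big)$. In particular
this holds for $r\ge r_0$.

For fixed $z$ consider the trigonometric polynomial
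\[ P_z(\theta)=\sum_{\bb\in\Ncal}X(z,\bb)\,
e\Big(\sum_\beta\theta_\beta\bb^\beta\Big), \]
so that $W(z)=B^{-2k}\sup_\theta|P_z(\theta)|$. The frequencies of $P_z^r$
lie in $\prod_\beta[1,rB^{|\beta|}]$, so there are $O(B^D)$ of them. By
Cauchy's inequality and Parseval's identity,
\[ \sup_\theta|P_z(\theta)|^{2r}\ll B^D\int|P_z(\theta)|^{2r}\,d\theta, \]
the integral being over the unit cube. When we sum the integral over $z$,
we obtain the sum of $\Sigma(\underline{\bb})$ over the solutions of
(\ref{system}) in $\Ncal^{2r}$. Lemmas \ref{lem_Weil} and \ref{lem_bad}
therefore yield
\[ \sum_zW(z)^{2r}\ll B^{D-4kr}\big(qB^{(3k-1)r}+q^{1/2}J(B)\big). \]
Proposition \ref{prop_phase} now follows from (\ref{PPW}).

\subsection{Proofs of Theorems \ref{thm_general} and \ref{thm_forms}}
Let $F(\xb)$ be the summand in Theorem \ref{thm_general}, and write
$\Bcal=\prod_i(N_i,N_i+H_i]$. Take $B=\lfloor q^{1/(2R)}\rfloor$,
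$A=\lfloor K/B\rfloor$ and $w_j=L(\vb_j)$. For $a\in[A]$ and $b\in[B]^k$,
the vector
\[ \sbf=a(b_1\vb_1+\dots+b_k\vb_k) \]
has $|s_i|\le kH_i$. Hence
\[ \sum_{\xb\in\Bcal}F(\xb)=\sum_{\xb\in\Bcal^*}
\mathbf 1_\Bcal(\xb+\sbf)F(\xb+\sbf),\qquad
\Bcal^*=\prod_i(N_i-kH_i,N_i+(k+1)H_i]. \]
We average over $a$ and $b$ and insert (\ref{Fourier}), obtaining
\[ \sum_{\xb\in\Bcal}F(\xb)\ll\frac{(\log q)^n}{A}\sum_{a\le A}
\sum_{\xb\in\Bcal^*}\sup_\xi\Big|B^{-k}\sum_{b\in[B]^k}
e(\xi\cdot\sbf)F(\xb+\sbf)\Big|. \]

Fix $a$, $\xb$ and $\xi$. The factor $g_j(\xb+\sbf)$ does not depend on
$b_j$. The phase $\xi\cdot\sbf+f(\xb+\sbf)$ is a polynomial in $b$ of
degree at most $d$. Moreover
\[ \chi(L(\xb+\sbf)+c)=\chi(a)\chi(z+w_1b_1+\dots+w_kb_k),\qquad
z=\frac{L(\xb)+c}{a}. \]
By Lemma \ref{lem_box}, the average over $b$ has modulus at most
$T(z)^{1/2^k}$. By H\"older's inequality, the mean of $T^{1/2^k}$ is at
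most the $2^k$-th root of the mean of $T$. Theorem \ref{thm_general}
follows on applying Lemma \ref{lem_key} to $\Bcal^*$.

For Theorem \ref{thm_forms} we must decide which form is to play the part
of $L$. A large height forces $K$ to be small, and we compensate by
choosing a form with many values.

Clearly $\hh<q$. By the minimality of $\hh$, we may relabel the forms so
that $L_1(\vb)=0$ implies $L_2(\vb)=0$ for every $\vb$ with entries of
size less than $\hh$. On the cube $Q=\{0,\dots,\hh-1\}^n$, the value of
$L_1$ then determines the value of $L_2$. The pair $(L_1,L_2)$ takes at
least $\hh^2$ values on $Q$, as we see by varying two coordinates on which
these forms are independent. Thus $|L_1(Q)|\ge\hh^2$.

The cube $\Bcal$ contains a translate of the $u$-fold sumset of $Q$, where
$u=\lfloor H/\hh\rfloor$. If $\hh\ge2$, the Cauchy--Davenport theorem
gives
\[ Y:=|L_1(\Bcal)|\ge\min\big(q,u(\hh^2-1)+1\big)\gg\min(q,\hh H). \]
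If $\hh=1$ we have $Y\ge H$ trivially. With $K=H/\hh$ it follows in either
case that $KY\gg\min(q,H^2)$, and hence that $E(KY)\ll E(H^2)$.

For each $j\ge2$ there is a vector with entries of size at most $\hh$ at
which $L_j$ vanishes and $L_1$ does not. The function
$\chi_j(L_j(\xb)+c_j)$ is periodic with respect to this vector. So Theorem
\ref{thm_general} applies with $L=L_1$ and $k=t-1$, and proves the first
assertion of Theorem \ref{thm_forms}. The second follows from the choice
of $r$ in Section \ref{sec_r}.

\subsection{Proofs of Theorems \ref{thm_roots}, \ref{thm_onevar} and
\ref{thm_poly}}
The indicator function of the primitive roots is
\[ \frac{\varphi(q-1)}{q-1}\sum_{m\mid q-1}\frac{\mu(m)}{\varphi(m)}
\sum_{\mathrm{ord}(\chi')=m}\chi', \]
and the absolute values of its coefficients have sum $O(q^\ep)$. Insert
this for each $L_i(\xb)+c_i$ and expand the product. Each $L_i+c_i$
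vanishes at no more than $H^{n-1}$ points of the cube. We may therefore
replace every principal character by $1$, at a total cost
$O(H^{n-1}q^\ep)$.

The term in which no character remains is the main term. If one character
remains, we apply (\ref{Burgess}) in a variable on which its form depends.
If several remain, we apply Theorem \ref{thm_forms}, noting that a
subsystem has height at most $\hh$. Prescribed Legendre symbols are
handled in the same way. This proves Theorem \ref{thm_roots}.

For Theorem \ref{thm_onevar}, put $s=d+1$ and
\[ G_h(x)=w(x)\mathbf 1_{(N,N+H]}(x)\prod_{i=1}^t\chi(x+ih). \]
If $g$ is supported on $H$ consecutive integers, Cauchy's inequality gives
$U_j(g)^2\le(2H)^jU_{j+1}(g)$. Also $U_1(g)=|\sum g|^2$, and $U_s$ is
unchanged when its argument is multiplied by $e(f)$. Hence
\begin{equation}\label{Weyl}
\sup_f\Big|\frac1{2H}\sum_xG_h(x)e(f(x))\Big|^{2^s}\le
\frac{U_s(G_h)}{(2H)^{s+1}}.
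\end{equation}

Now $\sum_{h\le K}U_s(G_h)$ is a sum over the box of $(x,\mb,h)$ with
$N<x\le N+H$, $|m_j|<H$ and $0<h\le K$. Its summand is $\chi(x+h)$ times
bounded functions of the $k=2^s(t+1)-1$ forms
\[ x+\om\cdot\mb+ih,\qquad \om\in\{0,1\}^s,\quad 0\le i\le t,\quad
(\om,i)\ne(\mathbf 0,1). \]
If $i\ne1$, such a form vanishes at $(-i,\mathbf 0,1)$. If $i=1$ and
$\om_j=1$, it vanishes at $(1,-\mathbf e_j,0)$. The form $x+h$ vanishes at
none of these vectors. We apply Theorem \ref{thm_general} with no phase,
with $Y=H$, and with $K/t$ in place of $K$. For sufficiently large $r$ it
gives
\[ \sum_{h\le K}U_s(G_h)\ll KH^{s+1}q^{-\delta} \]
with some $\delta>0$. Theorem \ref{thm_onevar} follows from (\ref{Weyl})
and H\"older's inequality.

Lastly, we need a one-dimensional case of the main theorem of \cite{KKL},
which builds on work of Peluse \cite{Pel20}. For $P_1,\dots,P_t$ as in
Theorem \ref{thm_poly}, there are $k\ge2$ and $\gamma>0$ with the
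following property. If $g_0,\dots,g_t$ are bounded by $1$, and $g_0$ is
supported on $H=M^\ell$ consecutive integers, then
\[ \sum_x\sum_{0<y\le M}g_0(x)\prod_{i=1}^tg_i(x+P_i(y))\ll
HM\Big(\frac{U_k(g_0)}{H^{k+1}}+\frac1M\Big)^\gamma. \]
(The result is phrased in \cite{KKL} using box norms along progressions.
Here these have bounded step and length about $H$, so by positivity they
are dominated by the Gowers norm.) Take $g_0=\chi\mathbf 1_{(N,N+H]}$ and
$g_1=\dots=g_t=\chi$. Theorem \ref{thm_poly} is then a consequence of
Theorem \ref{thm_Gowers}.

\section{Proof of Lemma \ref{lem_A}}\label{sec_lemma}
Let $H_1,\dots,H_n$ be the sides of $\Bcal$. We may suppose that
$Y=|L(\Bcal)|$, in which case $Y\ge A$. The sum $\sum_z\Acal(z)^2$ counts
the solutions of
\[ a'(L(\xb)+c)=a(L(\xb')+c),\qquad \xb,\xb'\in\Bcal,\quad a,a'\in[A]. \]
By symmetry it is enough to consider $a'\le a$. Fix such a pair, and write
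$a=mu$ and $a'=mu'$ with $(u,u')=1$. The equation becomes
\[ L(\yb)=(u-u')c,\qquad \yb=u'\xb-u\xb'. \]

The vector $\yb$ lies in a fixed box with sides at most $2uH_i$. Let $Z$
be the set of points of this box at which $L$ has the required value. By
the Cauchy--Davenport theorem, $L$ takes at least
$\min(q,u(Y-1)+1)$ values on the $u$-fold sumset of $\Bcal$. Since
$u\le Y$, this number is $\gg\min(q,uY)$. Choose a subset $Z'$ of the
sumset on which $L$ takes each of its values exactly once.

The sums $\yb+\yb'$ with $\yb\in Z$ and $\yb'\in Z'$ are distinct, because
$L(\yb+\yb')$ determines $\yb'$. They lie in a box with sides at most
$3uH_i$. Therefore
\[ |Z|\ll_n\frac{u^n|\Bcal|}{\min(q,uY)}. \]

A given $\yb$ determines $\xb$ modulo $u$, and $\xb$ then determines
$\xb'$. As $u\le H_i$, each $\yb$ arises from at most $2^n|\Bcal|u^{-n}$
pairs $\xb,\xb'$. So the pair $a,a'$ contributes
\[ \ll_n|\Bcal|^2\Big(\frac1q+\frac1{uY}\Big). \]
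The lemma follows on summing over $a$ and $a'$, since
\[ \sum_{m\le A}\ \sum_{u\le A/m}\ \sum_{u'\le u}\frac1u
\le\sum_{m\le A}\frac Am\ll A\log q. \]

\end{document}
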